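# Partition Lie algebroids without finiteness hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brantner and Mathew classified formal moduli problems over a field by partition Lie algebras. Brantner, Magidson and Nuiten extended this to locally coherent qcqs schemes over coherent rings. We prove the classification for an arbitrary map of animated rings or of connective $\mathbb E_\infty$-rings, and then for formal thickenings of an arbitrary prestack with deformation theory, such as an Artin stack. No coherence, quasi-compactness or finite presentation is assumed. We assume only that the modules by which one deforms are truncated, and we show that this assumption cannot be dropped.

## 1. Introduction

Throughout, "ring" means either animated commutative ring or connective $\mathbb E_\infty$-ring. All statements and proofs hold in both settings. Categories are $\infty$-categories, $\mathcal S$ denotes spaces, and $\operatorname{Hom}$ denotes mapping spectra. An object is *truncated* if $\pi_i=0$ for $i\gg0$, and *$k$-connective* (for $k\in\mathbb R$) if $\pi_i=0$ for $i<k$.

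### 1.1 Previous results

Lurie [DAGX] and Pridham [P] identified formal moduli problems over a field of characteristic zero with dg Lie algebras. Brantner and Mathew [BM] treated every field, also relative to a complete local Noetherian base. They showed that the tangent complex identifies formal moduli problems with algebras over a sifted-colimit-preserving monad built from partition complexes. The strongest related results I know are the following.

* Hennion [He] and Nuiten [N] treat thickenings of a truncated $\mathbb Q$-algebra by perfect modules.
* Gaitsgory and Rozenblyum [GR, Ch. 8] prove monadicity of the tangent complex for formal thickenings of prestacks that have deformation theory and are locally almost of finite type over a field of characteristic zero. As noted in [BMN], their argument fails in characteristic $p$.
* Brantner, Magidson and Nuiten [BMN], building on [BCN], classify formal thickenings $X\to Y$ in any characteristic. They require $X$ to be a locally coherent qcqs derived scheme over a coherent animated ring, and $X\to Y$ to be locally almost of finite presentation.
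* Marlasca Aparicio [MA] removes the finiteness condition on the thickening when $X$ is the spectrum of a field.

Sotto [So] works with formal thickenings of Artin stacks, and explicitly leaves aside their description by Lie algebroids over a general base.

### 1.2 The affine theorem

Fix any map of rings $R\to B$. A *coefficient system* is an essentially small full subcategory $\mathcal K$ of connective $B$-modules closed under finite colimits. It is *truncated* if each of its objects is.

Let $\mathcal M$ be the stable category of reduced excisive functors $\mathcal K\to\mathrm{Sp}$. Via $\Omega^\infty$, it is also the category of reduced excisive functors $\mathcal K\to\mathcal S$ [HA, §1.4.2]. A $B$-module $N$ has a dual $N^\vee=\operatorname{Hom}_B(N,-)\in\mathcal M$. If $\mathcal K$ consists of the connective perfect modules, then $\mathcal M=\mathrm{Mod}_B$. If $B$ is coherent and $\mathcal K$ consists of the connective coherent modules, then $\mathcal M$ is the category of pro-coherent modules.

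We work with $R$-algebras $A$ equipped with a map to $B$, and put
$$\cot(A)=B\otimes_AL_{A/R},\qquad h_A=\operatorname{Map}(A,-).$$
Given $I\in\mathcal K$ and a map $\eta:A\to B\oplus I[1]$, put $A_\eta=A\times_{B\oplus I[1]}B$. We call $A_\eta\to A$ *elementary*. Let $\mathrm{Art}$ be the smallest full subcategory containing $B$ and closed under $A\mapsto A_\eta$. Let $\mathrm{Sqz}\subset\mathrm{Art}$ be the full subcategory of trivial square-zero extensions $B\oplus I$ with $I\in\mathcal K$.

A *formal moduli problem* is a functor $F:\mathrm{Art}\to\mathcal S$ such that $F(B)\simeq *$ and, for all $\eta$,
$$F(A_\eta)\xrightarrow{\ \sim\ }F(A)\times_{F(B\oplus I[1])}F(B).\tag{1}$$
A *partition Lie algebroid* is a functor $F:\mathrm{Sqz}\to\mathcal S$ such that $I\mapsto F(B\oplus I)$ is reduced and excisive. In other words, it is an object of $\mathcal M$ with a coherent action of all André–Quillen cohomology operations.

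Call these categories $\mathrm{FMP}$ and $\mathrm{LieAlgd}$. Each has a tangent functor $T$ to $\mathcal M$, given by $\Omega^\infty TF(I)=F(B\oplus I)$. Note that $Th_A=\cot(A)^\vee$.

Let $c_w(I)$ be the weight $w$ part of $B\otimes_{B\oplus I}L_{(B\oplus I)/B}$, where $I$ has weight one. Expanding the bar construction as in [BM, §§5.1–5.2] gives $c_1(I)=I$ and
$$c_w(I)\simeq\big(\widetilde C_*(\Sigma|\Pi_w|^\diamond;B)\otimes_B I^{\otimes w}\big)_{\Sigma_w}\qquad(w\ge2).$$
Here $\Pi_w$ is the partition complex. The orbits are homotopy orbits for $\mathbb E_\infty$-rings and derived strict orbits for animated rings.

**Theorem A.** *Let $R\to B$ be any map of rings and $\mathcal K$ any truncated coefficient system.*

1. *Restriction $\mathrm{FMP}\to\mathrm{LieAlgd}$ is an equivalence.*
2. *The functor $T:\mathrm{FMP}\to\mathcal M$ is monadic and preserves sifted colimits.*
3. *Its monad has underlying functor*
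$$V\longmapsto L_{B/R}^\vee\oplus\bigoplus_{w\ge1}\mathrm{Lie}_w(V),$$
*where $\mathrm{Lie}_w:\mathcal M\to\mathcal M$ is the unique sifted-colimit-preserving extension of $I^\vee\mapsto c_w(I)^\vee$.*

For $R=B$ a field and perfect coefficients, this is the partition Lie algebra monad of [BM]. In general, the cofibre $\mathfrak g$ of $L_{B/R}^\vee=Th_B\to TF$ has an anchor $\mathfrak g\to L_{B/R}^\vee[1]$, which is the convention of [BMN] and [MA]. Since the affine theorems of those papers also identify the monad of the tangent functor, our Lie algebroids agree with theirs where both are defined.

**Theorem B.** *Suppose that $B\in\mathcal K$ and that $\mathcal K$ is not truncated. Then $T:\mathrm{FMP}\to\mathcal M$ does not preserve geometric realisations.*

So, with perfect coefficients, $T$ identifies $\mathrm{FMP}$ with the algebras over a sifted-colimit-preserving monad on $\mathrm{Mod}_B$ **if and only if** $B$ is truncated. In particular, the truncatedness hypothesis in [He] and [N] is necessary.

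### 1.3 The global theorem

Let $\mathcal R$ be the category of truncated $R$-algebras. A *prestack* is a functor $\mathcal R\to\mathcal S$. In this context we take spaces and spectra in a larger universe, so that $\mathcal R$ and all categories of modules count as small.

A *nilpotent extension* is a map in $\mathcal R$ that is surjective on $\pi_0$ with nilpotent kernel. A prestack *has deformation theory* if it preserves every pullback $C\times_{C_0}C_1$ in which $C\to C_0$ is a nilpotent extension. Derived schemes and Artin stacks are examples. Put
$$Y_{\inf}(C)=\operatorname*{colim}_J\,Y(\pi_0C/J),$$
where $J$ runs through the nilpotent ideals of $\pi_0C$.

Let $X$ have deformation theory. A *formal thickening* of $X$ is a map $X\to Y$ such that $Y$ has deformation theory and $X_{\inf}\to Y_{\inf}$ is an equivalence. These form a category $\mathrm{Form}_X$. It contains the formal moduli stacks of [BMN] as a full subcategory. Indeed, if $X\to Y$ is locally almost of finite presentation, then $X_{\inf}(C)\to Y_{\inf}(C)$ is a base change of $X(C_{\rm red})\to Y(C_{\rm red})$.

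For $B\in\mathcal R$, a subscript $B$ refers to the coefficient system of *all* truncated connective $B$-modules. For a map $f:B\to B'$, precomposition with $A'\mapsto B\times_{B'}A'$ defines functors $f^!$ on $\mathrm{FMP}$ and $\mathrm{LieAlgd}$. Precomposition with restriction of scalars defines $f^!:\mathcal M_B\to\mathcal M_{B'}$, and $Tf^!\simeq f^!T$.

If $Y$ has deformation theory and $y\in Y(B)$, then
$$\widehat Y_y(A)=Y(A)\times_{Y(B)}\{y\}$$
is a formal moduli problem, and $f^!\widehat Y_y\simeq\widehat Y_{f(y)}$. Taking limits over all $B\in\mathcal R$ and $x\in X(B)$, define
$$\mathcal M(X)=\lim_{(B,x)}\mathcal M_B,\qquad \mathrm{LieAlgd}(X)=\lim_{(B,x)}(\mathrm{LieAlgd}_B)_{\mathfrak t_x/},\qquad\text{where }\mathfrak t_x=\widehat X_x|_{\mathrm{Sqz}}.$$
Each $Y\in\mathrm{Form}_X$ has a tangent complex $T_Y=(T\widehat Y_x)_x\in\mathcal M(X)$.

**Theorem C.** *Let $R$ be any ring and $X$ any prestack with deformation theory.*

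1. *The functor $Y\mapsto(\widehat Y_x|_{\mathrm{Sqz}})_x$ is an equivalence $\mathrm{Form}_X\simeq\mathrm{LieAlgd}(X)$.*
2. *The functor $T:\mathrm{Form}_X\to\mathcal M(X)$ is monadic and preserves sifted colimits.*
3. *Its monad has underlying functor $V\mapsto T_X\oplus\mathrm{Lie}_X(V)$, where $\mathrm{Lie}_X(V)_x\simeq\bigoplus_w\mathrm{Lie}_w(V_x)$ at every point $x$.*

### 1.4 What is new

Theorem A removes the coherence hypotheses from the affine theorem of [BMN], the field hypothesis from [BM] and [MA], and the characteristic hypothesis from [He] and [N]. For instance, it applies with $\mathcal M=\mathrm{Mod}_B$ to every ordinary commutative ring $B$. Theorem C passes from schemes to arbitrary prestacks with deformation theory, and from finitely presented thickenings to all thickenings. To my knowledge Theorem B is also new.

The proofs in [BM] and [BMN] rest on Koszul duality for complete rings with finiteness properties. We use no completions. We reduce the theorem to an Eilenberg–Moore property of the cotangent complex (§3), which follows from a connectivity estimate (§2).

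Controlling totalisations by the connectivity of cubes is a method of Goodwillie [G] and Dundas [D], applied to ring spectra in [CH] and [Sc]. Describing Lie algebras as functors on trivial square-zero extensions follows an idea of Hennion [He]. Proposition 6.2 is a version, without finiteness conditions, of a comparison in [GR, Ch. 5] and [BMN].

## 2. An Eilenberg–Moore theorem for the cotangent complex

Write $\mathrm{Sym}^*=\bigoplus_{m\ge0}\mathrm{Sym}^m$ for the free $B$-algebra functor, and $\mathrm{Sym}^+=\bigoplus_{m\ge1}\mathrm{Sym}^m$. We use two standard facts.

**(S1)** The functor $\mathrm{Sym}^*$ preserves sifted colimits and takes finite sums to tensor products. If $N$ is $k$-connective and $k,m\ge1$, then $\mathrm{Sym}^mN$ is $(k+m-1)$-connective. This is clear for $\mathbb E_\infty$-rings; see [SAG, §25.2.4] for animated rings.

**(S2)** If $H$ is an augmented $B$-algebra with augmentation ideal $\bar H$, then the monadic bar resolution gives a natural equivalence
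$$B\otimes_HL_{H/B}\simeq\big|(\mathrm{Sym}^+)^{\circ\bullet}(\bar H)\big|.$$

Fix a finite set $W$. A *cube* is a functor $E$ on the poset of subsets of $W$. For a cube of spectra or modules and $U\subset W$, let $\phi_UE$ be the total fibre of the restriction of $E$ to the subsets of $U$. In particular, $\phi_\emptyset E=E(\emptyset)$.

Call $E$ **good** if $\phi_UE$ is $|U|$-connective for every $U\subset W$. Good cubes are closed under colimits, extensions and retracts. Constant cubes with connective value are good.

**Lemma 2.1.** *Good cubes of $B$-modules are closed under pointwise tensor products and under each $\mathrm{Sym}^m$. Good cubes of spectra are closed under pointwise smash products.*

*Proof.* Let $Q_U$ be the cube that is constant with value $B$ on the subsets disjoint from $U$, and zero elsewhere. It is the total cofibre of the cubes corepresenting evaluation at the subsets of $U$. Hence $\operatorname{Hom}(Q_U,E)=\phi_UE$. Also $Q_U\otimes_B Q_{U'}=Q_{U\cup U'}$, and $\phi_UQ_{U'}$ is $B$ if $U\subset U'$ and zero otherwise. Thus $Q_U\otimes_BN$ is good whenever $N$ is $|U|$-connective.

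Put $G_U=Q_U[|U|]$ and $G=\bigoplus_UG_U$. The functors $\phi_U$ preserve colimits and are jointly conservative, so $G$ is a compact generator of the category of cubes. A cube $E$ is good exactly when $\operatorname{Hom}(G,E)$ is connective. In particular, $\Lambda=\operatorname{End}(G)$ is connective.

By Morita theory, good cubes correspond to connective $\Lambda$-modules, and these are generated under sifted colimits by finite free modules [HA, §§7.1.2, 7.1.4]. So good cubes are generated under sifted colimits by finite sums of the $G_U$.

Since $G_U\otimes_B G_{U'}=Q_{U\cup U'}[|U|+|U'|]$ is good, tensor products preserve good cubes. The same argument applies to spectra. For symmetric powers, (S1) now reduces us to a single $G_U$. For $m\ge1$, the cube $\mathrm{Sym}^mG_U=Q_U\otimes_B\mathrm{Sym}^m(B[|U|])$ is good by (S1). ∎

**Proposition 2.2.** *Let $S\mapsto A^S$ be a cube of rings over $B$. If the cube of spectra $S\mapsto A^S[1]$ is good, then so is $S\mapsto L_{B/A^S}$.*

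*Proof.* Put $H^S=B\otimes_{A^S}B$. Its underlying spectrum is the colimit of the semisimplicial bar construction $B\otimes(A^S)^{\otimes\bullet}\otimes B$, with tensor products over the sphere. The skeletal filtration has graded pieces
$$B\otimes(A^S[1])^{\otimes q}\otimes B\qquad(q\ge0).$$
These cubes are good by Lemma 2.1, so $S\mapsto H^S$ is good.

Regard $H^S$ as an augmented $B$-algebra. The cube of augmentation ideals $\bar H^S$ is a retract of $H^S$, so it is good. Base change for the cotangent complex and (S2) give, naturally in $S$,
$$L_{B/A^S}\simeq B\otimes_{H^S}L_{H^S/B}\simeq\big|(\mathrm{Sym}^+)^{\circ\bullet}(\bar H^S)\big|.$$
By Lemma 2.1 this is a colimit of good cubes. ∎

Now let $A$ be any $R$-algebra over $B$, let $I$ be a connective $B$-module, put $M=I[1]$, and let $\eta:A\to B\oplus M$ be a map over $B$. For a finite set $S$, use the sum map $M^{\oplus S}\to M$ to define
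$$A^S=A\times_{B\oplus M}(B\oplus M^{\oplus S}).\tag{2}$$
This is functorial in $S$, and $A^\emptyset=A_\eta$. For $S\neq\emptyset$, the sum map is isomorphic to a product projection, so $A^S\simeq A\times_B(B\oplus M^{\oplus(|S|-1)})$. Restricting to the sets $[n]=\{0,\dots,n\}$ gives a coaugmented cosimplicial ring $A_\eta\to A^{[\bullet]}$.

We use the standard fact that a limit over $\Delta_{\le n}$ can be computed over the poset of nonempty subsets of $[n]$ [HA, Lemma 1.2.4.17]. It is therefore a finite limit, and it lowers connectivity by at most $n$.

**Theorem 2.3.** *The fibre of $\cot(A_\eta)\to\lim_{\Delta_{\le n}}\cot(A^{[\bullet]})$ is $n$-connective. Consequently, if $\mathcal K$ is truncated, then*
$$\big|\cot(A^{[\bullet]})^\vee\big|\longrightarrow\cot(A_\eta)^\vee\tag{3}$$
*is an equivalence in $\mathcal M$.*

*Proof.* Take $W=[n]$. For the cube (2) we have $\phi_\emptyset=A_\eta$, $\phi_{\{i\}}=I$, and $\phi_U=0$ for $|U|\ge2$. So its suspension is good. By Proposition 2.2, the total fibre of $S\mapsto L_{B/A^S}$ is $(n+1)$-connective.

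The fibre sequence $\cot(A^S)\to L_{B/R}\to L_{B/A^S}$ has constant middle term. So the total fibre $\Phi_n$ of $S\mapsto\cot(A^S)$ is $n$-connective. This is the first claim.

Evaluated at $K\in\mathcal K$, the cofibre of (3) is $\operatorname{colim}_n\operatorname{Hom}_B(\Phi_n,K)$. If $\pi_iK=0$ for $i>d$, then the $n$-th term has homotopy only in degrees $\le d-n$. So the colimit vanishes. ∎

## 3. Proof of Theorem A(1) and A(2)

For now $\mathcal K$ is arbitrary. We treat two cases together:

* $\mathcal A=\mathrm{Art}$ and $\mathcal F=\mathrm{FMP}$, with $\mathcal E$ the set of all maps $\eta:A\to B\oplus I[1]$ with $A\in\mathrm{Art}$ and $I\in\mathcal K$;
* $\mathcal A=\mathrm{Sqz}$ and $\mathcal F=\mathrm{LieAlgd}$, with $\mathcal E$ the set of zero maps $B\oplus J\to B\to B\oplus I[1]$ with $I,J\in\mathcal K$.

We have $A_\eta\times_BC=(A\times_BC)_{\eta\circ\mathrm{pr}}$. By induction, $\mathrm{Art}$ is closed under finite products and formal moduli problems preserve them. A reduced functor $G:\mathcal K\to\mathcal S$ is excisive if and only if $G(I)\simeq\Omega G(I[1])$ for all $I$ [HA, Prop. 1.4.2.13]. So in both cases $\mathcal F$ is the full subcategory of
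$$\mathcal P=\{\text{finite-product-preserving functors }\mathcal A\to\mathcal S\}$$
defined by condition (1) for $\eta\in\mathcal E$.

We recall from [HTT, §5.5.8] that $\mathcal P$ is presentable, that its sifted colimits are computed pointwise, that the $h_A$ generate it under sifted colimits, and that $h_A\sqcup h_C=h_{A\times_BC}$. Each $h_A$ lies in $\mathcal F$.

**Proposition 3.1.** *The following are equivalent:*

* *(a) $T:\mathcal F\to\mathcal M$ preserves sifted colimits;*
* *(b) $T$ preserves geometric realisations;*
* *(c) the map (3) is an equivalence for all $\eta\in\mathcal E$.*

*Proof.* For $\eta\in\mathcal E$, consider the map $\gamma_\eta:|h_{A^{[\bullet]}}|\to h_{A_\eta}$ in $\mathcal P$. We first show that $\mathcal F$ consists of the objects local for all $\gamma_\eta$.

Let $F\in\mathcal P$ and put $G(N)=F(B\oplus N)$. The natural map
$$F(A^S)\to F(A)\times_{G(M)}G(M^{\oplus S})$$
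is an equivalence for $S\ne\emptyset$, because (2) is then a pullback along a product projection. The functor $S\mapsto M^{\oplus S}$ extends to partially defined maps of sets, so the coaugmented cosimplicial object $0\to M^{\oplus[\bullet]}$ is split. Hence $\operatorname{Tot}G(M^{\oplus[\bullet]})=G(0)$, and
$$\operatorname{Tot}F(A^{[\bullet]})\simeq F(A)\times_{G(M)}G(0).$$
Thus $F$ is $\gamma_\eta$-local exactly when (1) holds. Let $\ell:\mathcal P\to\mathcal F$ be the resulting localisation.

It follows that $h_{A_\eta}$ is the realisation of $h_{A^{[\bullet]}}$ in $\mathcal F$. This proves (b)⇒(c), and (a)⇒(b) is trivial.

Assume (c). Let $D:\mathcal P\to\mathcal M$ be restriction along $I\mapsto B\oplus I$, followed by the left adjoint of the inclusion $\mathcal M\subset\operatorname{Fun}(\mathcal K,\mathcal S)$. Then $D$ preserves sifted colimits, and $D|_{\mathcal F}=T$. Put
$$\mathcal W=\{f\text{ a map in }\mathcal P:\ D(f\sqcup\mathrm{id}_Y)\text{ is an equivalence for every }Y\in\mathcal P\}.$$

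This class contains the equivalences and satisfies two-out-of-three. In the arrow category, it is closed under sifted colimits, because $D(-\sqcup Y)$ preserves them. It is closed under finite coproducts, because $f\sqcup g=(f\sqcup\mathrm{id})\circ(\mathrm{id}\sqcup g)$. So it is closed under all colimits. It is then closed under cobase change, since a cobase change of $f$ is a pushout of $f$ and two identity maps in the arrow category. Thus $\mathcal W$ is strongly saturated.

Each $\gamma_\eta$ lies in $\mathcal W$. Indeed, by passage to sifted colimits it suffices to test $Y=h_C$. Then $\gamma_\eta\sqcup\mathrm{id}_Y=\gamma_{\eta\circ\mathrm{pr}}$, where $\eta\circ\mathrm{pr}:A\times_BC\to B\oplus M$ again lies in $\mathcal E$. The functor $D$ sends this map to the map (3) for $\eta\circ\mathrm{pr}$.

By [HTT, Prop. 5.5.4.15], $\mathcal W$ therefore contains every unit map $F\to\ell F$. So $D\simeq T\ell$. For a sifted diagram $(F_i)$ in $\mathcal F$, we get
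$$T(\operatorname{colim}^{\mathcal F}F_i)=T\ell(\operatorname{colim}^{\mathcal P}F_i)=D(\operatorname{colim}^{\mathcal P}F_i)=\operatorname{colim}TF_i.\qquad∎$$

We also need a remark about $\mathcal M$. For $I\in\mathcal K$, the Yoneda lemma gives $\operatorname{Map}(I^\vee,V)=\Omega^\infty V(I)$. So $V$ is the colimit of the $I^\vee$ over the category of maps $I^\vee\to V$. That category has finite coproducts, hence is sifted. Consequently:

**(†)** A sifted-colimit-preserving functor on $\mathcal M$ is the left Kan extension of its restriction to the objects $I^\vee$ with $I\in\mathcal K$.

*Proof of Theorem A(1) and A(2).* Let $\mathcal K$ be truncated. In both cases $\mathcal F$ is presentable and $T$ preserves limits. By Theorem 2.3 and Proposition 3.1, $T$ preserves sifted colimits. It is conservative: this is clear for $\mathrm{LieAlgd}$, and follows for $\mathrm{FMP}$ by induction using (1). By the adjoint functor theorem and the Barr–Beck–Lurie theorem, $T$ has a left adjoint and is monadic.

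Let $\mathrm{Free}$ and $\mathrm{Free}'$ be the left adjoints for $\mathrm{FMP}$ and $\mathrm{LieAlgd}$. The restriction functor $\rho:\mathrm{FMP}\to\mathrm{LieAlgd}$ commutes with $T$, so it preserves sifted colimits. The canonical map $\mathrm{Free}'(V)\to\rho\,\mathrm{Free}(V)$ is an equivalence for $V=I^\vee$, since both sides are corepresented by $B\oplus I$. By (†) it is an equivalence for all $V$. So $\rho$ induces an equivalence of monads, and is therefore an equivalence [HA, Cor. 4.7.3.16]. ∎

## 4. Proof of Theorem A(3)

Give a connective module $N$ weight one. By (S2), $c_w(N)$ is the realisation of the weight $w$ part of $(\mathrm{Sym}^+)^{\circ\bullet}(N)$.

**Lemma 4.1.** *For every connective $I$, the module $c_w(I)$ is $\lfloor\frac12\log_2w\rfloor$-connective.*

*Proof.* Consider positively graded modules whose weight $w$ part is $(1+\log_2w)$-connective for every $w$. This class is closed under $\mathrm{Sym}^+$, by (S1) and the inequalities
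$$m+\log_2v\ge1+\log_2(mv),\qquad 2+\log_2u+\log_2v\ge1+\log_2(u+v)$$
for positive integers $m,u,v$. So if $N$ is $1$-connective, then $c_w(N)$ is $(1+\log_2w)$-connective.

Now apply Theorem 2.3 with $R=A=B$ and $\eta=0$. Then $A^S=B\oplus N^S$, where
$$N^S=\operatorname{fib}\big(I[1]^{\oplus S}\to I[1]\big).\tag{4}$$
Here $N^\emptyset=I$, and $N^S$ is $1$-connective for $S\ne\emptyset$. The diagram of cotangent complexes splits by weight. So the map
$$c_w(I)\to\lim_{\Delta_{\le n}}c_w(N^{[\bullet]})$$
has $n$-connective fibre and $(1+\log_2w-n)$-connective target. Take $n=\lfloor\frac12\log_2w\rfloor$. ∎

The maps $B\to B\oplus I\to B$ split the transitivity sequence. So, naturally in $I$,
$$\cot(B\oplus I)\simeq L_{B/R}\oplus\bigoplus_wc_w(I).$$
If $K$ is truncated, then by Lemma 4.1 only finitely many of the spectra $\operatorname{Hom}_B(c_w(I),K)$ have homotopy in any given degree. Their sum therefore equals their product, and
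$$T\,\mathrm{Free}(I^\vee)=\cot(B\oplus I)^\vee\simeq L_{B/R}^\vee\oplus\bigoplus_wc_w(I)^\vee.$$

Define $\mathrm{Lie}_w$ as the left Kan extension of $I^\vee\mapsto c_w(I)^\vee$. Applying (†) to $T\,\mathrm{Free}$ gives the formula in Theorem A(3). Each $\mathrm{Lie}_w$ is a retract of $T\,\mathrm{Free}$, so it preserves sifted colimits. Uniqueness follows from (†). ∎

## 5. Proof of Theorem B

Choose $K\in\mathcal K$ with infinitely many nonzero homotopy groups. Take $A=B\oplus B$, $I=B$ and $\eta=0$. By Proposition 3.1, it suffices to show that (3) is not an equivalence at $K$.

Let $N^S$ be as in (4), and put $C^S=B\oplus N^S$. Then $A^S$ is the trivial square-zero extension of $C^S$ by the $C^S$-module $B$.

For any $R$-algebra $C$ and connective $C$-module $J$, the module $J$ is naturally a retract of $C\otimes_{C\oplus J}L_{(C\oplus J)/R}$. Indeed, it is the summand $c_1(J)$ in the decomposition of §4, taken over $C$. So $\cot(A^S)$ has the following retract, naturally in $S$:
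$$B\otimes_{C^S}B\simeq\bigoplus_{j\ge0}E_j^S,\qquad E_j^S=(N^S[1])^{\otimes j}.$$
The displayed equivalence holds because the weight $j$ part of the normalised bar construction is $(N^S)^{\otimes j}$, placed in simplicial degree $j$. Note that $E^\emptyset_j=B[j]$, while $E_j^S$ is $2j$-connective for $S\neq\emptyset$.

If (3) were an equivalence at $K$, then so would be its retract
$$\Big|\operatorname{Hom}_B\Big(\bigoplus_jE_j^{[\bullet]},K\Big)\Big|\longrightarrow\prod_jK[-j].$$
Any class in $\pi_0$ of the source comes from $\operatorname{Hom}_B(\bigoplus_j\lim_{\Delta_{\le n}}E_j^{[\bullet]},K)$ for some $n$. For $j>n$, the map $B[j]\to\lim_{\Delta_{\le n}}E_j^{[\bullet]}$ is null, because its target is $(2j-n)$-connective and $2j-n>j$. So the image on $\pi_0$ lies in $\bigoplus_j\pi_jK$, which is a proper subgroup of $\prod_j\pi_jK$. ∎

## 6. Formal thickenings of affine schemes

Fix $B\in\mathcal R$, and take all truncated connective $B$-modules as coefficients.

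**Lemma 6.1.** *The category $\mathrm{Art}_B$ consists of the nilpotent extensions $A\to B$. Every $\pi_0$-surjective map in $\mathrm{Art}_B$ is a finite composite of elementary maps. Hence formal moduli problems preserve pullbacks along such maps.*

*Proof.* Elementary maps are square-zero extensions, so the objects of $\mathrm{Art}_B$ are nilpotent extensions of $B$.

Let $A\to A_0$ be a $\pi_0$-surjective map between nilpotent extensions of $B$, with fibre $K\ne0$. Let $\mathfrak m=\ker(\pi_0A\to\pi_0B)$, let $n$ be minimal with $\pi_nK\neq0$, and put $J=\pi_nK/\mathfrak m\pi_nK$.

By the Hurewicz theorem for the cotangent complex ([HA, Thm. 7.4.3.1], [SAG, Prop. 25.3.6.1]), $B\otimes_{A_0}L_{A_0/A}$ is $(n+1)$-connective, and the canonical map from $K[1]$ identifies its $\pi_{n+1}$ with $J$. Truncating gives a derivation $\eta:A_0\to B\oplus J[n+1]$ and a factorisation $A\to(A_0)_\eta\to A_0$. The induced map of fibres $K\to J[n]$ is the projection on $\pi_n$.

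So the fibre of $A\to(A_0)_\eta$ has the homotopy groups of $K$, except that $\pi_nK$ is replaced by $\mathfrak m\pi_nK$. Since $\mathfrak m$ is nilpotent and $K$ is truncated, repeating this step terminates. This proves the second claim, and the case $A_0=B$ proves the first. The last claim follows from (1) by pasting pullback squares. ∎

In particular, nilpotent extensions are stable under pullback.

The functor $Y\mapsto Y_{\inf}$ is given pointwise by a filtered colimit, so it preserves colimits and finite limits. By cofinality, it is the reflection onto the prestacks that invert nilpotent extensions. Such prestacks have deformation theory.

**Proposition 6.2.** *Let $x$ be the tautological $B$-point of $\operatorname{Spec}B$. Then $Y\mapsto\widehat Y_x$ is an equivalence $\mathrm{Form}_{\operatorname{Spec}B}\simeq\mathrm{FMP}_B$.*

*Proof.* Let $u:\mathrm{Art}_B\to\mathcal R$ be the forgetful functor. Left Kan extension $u_!$ sends functors $F$ with $F(B)=*$ to prestacks under $\operatorname{Spec}B=u_!h_B$. Since $B$ is terminal in $\mathrm{Art}_B$, its right adjoint is $Y\mapsto\widehat Y_x$. We show that this adjunction restricts to the two categories in question, that its unit is invertible there, and that its right adjoint is conservative there.

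*A formula for $u_!F$.* Put $Z=(\operatorname{Spec}B)_{\inf}$, which is set-valued. An element $z\in Z(C)$ is given by compatible maps $B\to\pi_0C/J$ for all large nilpotent ideals $J$. We claim that
$$(u_!F)(C)\simeq\coprod_{z\in Z(C)}\operatorname*{colim}_J\,F(C\times_{\pi_0C/J}B).\tag{5}$$
The left side is the colimit of $F(A)$ over the category of pairs $(A\in\mathrm{Art}_B,\ A\to C)$. Let $\mathcal C_{z,J}$ be the full subcategory of pairs for which the two maps $A\to\pi_0C/J$, through $C$ and through $B$, agree.

Since $A\to B$ is a nilpotent extension, each pair lies in $\mathcal C_{z,J}$ for a unique $z$ and all large $J$. Morphisms of pairs preserve $z$. Finally, $\mathcal C_{z,J}$ has the terminal object $C\times_{\pi_0C/J}B$, because mapping spaces into a discrete ring are discrete. This proves (5), and gives a map $u_!F\to Z$.

*The prestack $u_!F$ is a formal thickening.* Let $F\in\mathrm{FMP}_B$. The fibre of $(u_!F)_{\inf}(C)\to Z(C)$ over $z$ is
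$$\operatorname*{colim}_{J'\subset J}F(\pi_0C/J'\times_{\pi_0C/J}B).$$
The pairs with $J'=J$ are cofinal, so this is $F(B)=*$. Thus $(u_!F)_{\inf}\simeq Z$.

Now let $C'=C\times_{C_0}C_1$, with $C\to C_0$ a nilpotent extension. Since $Z$ preserves this pullback, we may work over a fixed $z\in Z(C')=Z(C_1)$. Consider compatible quotients $Q_1\to Q_0$ of $\pi_0C_1\to\pi_0C_0$ by large nilpotent ideals. They form a filtered system, which is cofinal in (5) for each of the four rings. For each such pair,
$$C'\times_{Q_1}B\simeq(C\times_{Q_0}B)\times_{(C_0\times_{Q_0}B)}(C_1\times_{Q_1}B).$$
This is a pullback along a $\pi_0$-surjection, so $F$ preserves it by Lemma 6.1. Passing to the filtered colimit shows that $u_!F$ has deformation theory.

*The unit is invertible.* Let $A\in\mathrm{Art}_B$, and let $Q$ run through the quotients of $\pi_0B$ by nilpotent ideals. By (5), the fibre of $u_!F(A)\to u_!F(B)$ over $x$ is
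$$\operatorname*{colim}_Q\,F(A\times_QB)\times_{F(B\times_QB)}F(B).$$
By Lemma 6.1, the unit map from $F(A)$ to each term is an equivalence.

*The right adjoint is conservative.* Let $Y\in\mathrm{Form}_{\operatorname{Spec}B}$. The fibre of $Y(C)\to Y_{\inf}(C)=Z(C)$ over $z$ is
$$\operatorname*{colim}_J\,Y(C)\times_{Y(\pi_0C/J)}\{x\}\simeq\operatorname*{colim}_J\,\widehat Y_x(C\times_{\pi_0C/J}B),$$
because $Y$ has deformation theory. So a map inducing an equivalence on $\widehat Y_x$ is an equivalence. ∎

## 7. Proof of Theorem C

We use descent in the $\infty$-topos of prestacks [HTT, Thm. 6.1.3.9]: a prestack over a colimit is the same as a compatible family of prestacks over its terms.

**Part (1).** Put $Z=X_{\inf}$ and $Z_B=(\operatorname{Spec}B)_{\inf}$. Since $X=\operatorname{colim}_{(B,x)}\operatorname{Spec}B$, we have $Z=\operatorname{colim}_{(B,x)}Z_B$. So a prestack $Y$ over $Z$ is the same as the compatible family of prestacks $Y_x=Y\times_ZZ_B$.

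A formal thickening of $X$ is a prestack $Y$, under $X$ and over $Z$, that has deformation theory and satisfies $Y_{\inf}\simeq Z$. Both conditions can be checked on fibres over points $z\in Z(C)$. Every such point is represented by some $x\in X(B)$ with $B=\pi_0C/J$, and so lifts to $Z_B(C)$. Hence the two conditions hold for $Y\to Z$ if and only if they hold for every $Y_x\to Z_B$. Therefore
$$\mathrm{Form}_X\simeq\lim_{(B,x)}\mathrm{Form}_{X_x}.$$

The map $\operatorname{Spec}B\to X_x$ is a formal thickening, so $\mathrm{Form}_{X_x}=(\mathrm{Form}_{\operatorname{Spec}B})_{X_x/}$. Since $Z$ and $Z_B$ invert nilpotent extensions, $Y_x$ and $Y$ define the same formal moduli problem at $x$. Proposition 6.2 now shows that $Y\mapsto(\widehat Y_x)_x$ is an equivalence
$$\mathrm{Form}_X\simeq\lim_{(B,x)}(\mathrm{FMP}_B)_{\widehat X_x/}.\tag{6}$$
Restriction to $\mathrm{Sqz}$ commutes with the functors $f^!$. So Theorem A(1) identifies the right side of (6) with $\mathrm{LieAlgd}(X)$.

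**Part (2).** Each term on the right of (6) is presentable. By Theorem A(2), its tangent functor to $\mathcal M_B$ is conservative and preserves limits and sifted colimits. The functors $f^!:\mathcal M_B\to\mathcal M_{B'}$ preserve all limits and colimits, since these are computed pointwise in spectra. Hence the transition functors in (6) preserve limits and sifted colimits.

It follows that $\mathrm{Form}_X$ and $\mathcal M(X)$ are presentable [HTT, Thm. 5.5.3.18], and that their limits and sifted colimits are computed termwise. So $T$ is conservative and preserves limits and sifted colimits. It is therefore monadic.

**Part (3).** Let $\mathrm{Ptd}_X=(\mathrm{Form}_X)_{/X}$ be the category of formal thickenings with a retraction. Put $T^{\rm rel}Y=\operatorname{fib}(T_Y\to T_X)$.

Apply descent to $X=\operatorname{colim}\operatorname{Spec}B$, and check the two conditions on fibres as in part (1). This gives
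$$\mathrm{Ptd}_X\simeq\lim_{(B,x)}\mathrm{Ptd}_{\operatorname{Spec}B},$$
with transition functors $f^*$ given by base change. Here $\mathrm{Ptd}_{\operatorname{Spec}B}$ is the category of formal thickenings of $\operatorname{Spec}B$ over the base ring $B$. By Proposition 6.2 and Theorem A with $R=B$, the functor $T^{\rm rel}$ on this category is conservative, preserves sifted colimits, and has a left adjoint $\mathrm{Free}_B$ with
$$T^{\rm rel}\mathrm{Free}_B\simeq\bigoplus_w\mathrm{Lie}_w.$$

For $f:B\to B'$, deformation theory gives $T^{\rm rel}f^*\simeq f^!T^{\rm rel}$. In particular, $f^*$ preserves sifted colimits. We claim that the mate
$$\mathrm{Free}_{B'}(f^!V)\to f^*\mathrm{Free}_B(V)\tag{7}$$
is an equivalence.

By (†) we may take $V=I^\vee$, so that $\mathrm{Free}_B(V)=\operatorname{Spec}(B\oplus I)$. Put $I_n=\tau_{\le n}(B'\otimes_BI)$. Since all test modules and test rings are truncated,
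$$f^!(I^\vee)=\operatorname*{colim}_nI_n^\vee,\qquad f^*\operatorname{Spec}(B\oplus I)=\operatorname*{colim}_n\operatorname{Spec}(B'\oplus I_n).$$
On $\mathrm{Free}_{B'}(I_n^\vee)=\operatorname{Spec}(B'\oplus I_n)$, the map (7) is the one induced by $I\to I_n$. This is the structure map of the second colimit, which proves the claim.

It follows that the functors $\mathrm{Free}_B$ assemble to a left adjoint $\mathrm{Free}^{\rm rel}$ of $T^{\rm rel}:\mathrm{Ptd}_X\to\mathcal M(X)$ [HA, Cor. 4.7.4.18]. Put $\mathrm{Lie}_X=T^{\rm rel}\mathrm{Free}^{\rm rel}$. Then $\mathrm{Lie}_X(V)_x\simeq\bigoplus_w\mathrm{Lie}_w(V_x)$.

The forgetful functor $\mathrm{Ptd}_X\to\mathrm{Form}_X$ has right adjoint $Y\mapsto X\times Y$, with the product taken in $\mathrm{Form}_X$. Since $T$ preserves products, $T^{\rm rel}(X\times Y)=T_Y$. So the left adjoint of $T:\mathrm{Form}_X\to\mathcal M(X)$ is $\mathrm{Free}^{\rm rel}$ followed by the forgetful functor. The retraction onto $X$ splits the tangent complex of $\mathrm{Free}^{\rm rel}(V)$ naturally as $T_X\oplus\mathrm{Lie}_X(V)$. ∎
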